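\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\m}{\mathfrak m}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}

\title[Sharp Yamabe bounds on definite four-manifolds]{Sharp Yamabe Bounds for Definite Four-Manifolds via Six-Dimensional Entropy Comparison}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

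\begin{abstract}
Let $M$ be a closed oriented four-manifold with nonzero definite intersection form. We prove that every conformal class on $M$ has Yamabe constant at most $12\sqrt2\,\pi$, the value of the Fubini--Study class. Consequently,
\[
\sigma\bigl(k\CP^2\,\#\,l(S^1\times S^3)\bigr)=12\sqrt2\,\pi
\qquad(k\ge1,\ l\ge0).
\]
A larger Yamabe constant would produce a six-dimensional cone on which all circle-invariant densities have positive Perelman entropy. We exclude this by showing that fixed points with nonzero residue force invariant densities of almost nonpositive entropy, even at scales beyond the lifespan of the Ricci flow. The flow is replaced by a continuation in the coupling constant of a scalar curvature inequality. This part of the argument works in all dimensions and needs no spin structure.
\end{abstract}

\maketitle

\section{Introduction}

The total curvature of a closed surface is a topological invariant. In dimension $n\ge3$, an invariant can still be extracted from scalar curvature by a minimax. For a conformal class $C$ on a closed manifold $M^n$, put
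\[
Y(M,C)=\inf_{g\in C}\frac{\int_MR_g\,dV_g}{\operatorname{Vol}(M,g)^{(n-2)/n}},
\qquad
\sigma(M)=\sup_CY(M,C).
\]
The number $\sigma(M)$ is the Yamabe invariant of Kobayashi and Schoen \cite{Ko,Sc}. By Aubin \cite{Au} it never exceeds $\sigma(S^n)$. Values strictly between zero and $\sigma(S^n)$ are hard to determine, since they call for a sharp test function in every conformal class.

In dimension three, Bray and Neves \cite{BN} computed $\sigma(\mathbb{RP}^3)$. Loren \cite{Lo} has recently treated all spherical space forms; for lens spaces see also Mazurowski, Wang, Yao and Zhou \cite{MWYZ}. These recent proofs extend a group action to a Poincar\'e--Einstein filling and obtain an invariant test function from an interior fixed point.

In dimension four, LeBrun \cite{Le} proved that $\sigma(\CP^2)=12\sqrt2\,\pi$. Gursky and LeBrun \cite{GL} then used spin$^c$ Dirac operators to obtain
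\[
12\sqrt2\,\pi\le\sigma\bigl(k\CP^2\,\#\,l(S^1\times S^3)\bigr)\le4\pi\sqrt{2k+16}
\qquad(k=1,2,3).
\]
This leaves the value undetermined for $k=2,3$. For $k\ge4$ their method does not improve on $\sigma(S^4)=8\sqrt6\,\pi$. Our main result settles every $k$.

\begin{theorem}\label{thm:intro}
Let $M$ be a closed connected oriented smooth four-manifold with $b_2(M)>0$ and definite intersection form. Then
\[
\sigma(M)\le12\sqrt2\,\pi .
\]
Equality holds for $k\CP^2\,\#\,l(S^1\times S^3)$ whenever $k\ge1$ and $l\ge0$.
\end{theorem}

In particular, the bound holds for every complex surface of class VII with $b_2>0$, and it is an equality for all blow-ups of primary Hopf surfaces.

The spinorial bound deteriorates because the curvature of a spin$^c$ connection represents a characteristic class, whose square is at least $k$. We use instead a class of square one. Let $\Sigma^5\to M$ be the corresponding circle bundle. For $\CP^2$ this is the Hopf fibration, and the cone over $\Sigma$ is $\R^6$. If $Y(M,C)>12\sqrt2\,\pi$, we find a metric on $\Sigma$ whose cone satisfies, for invariant functions, a logarithmic Sobolev inequality strictly better than the Euclidean one.

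The Ricci flow suggests why this should be impossible. Replace the vertex by a tiny copy of $M$ fixed by the circle. The conjugate heat kernel based at a fixed point is invariant, and its entropy is nonpositive by Perelman's monotonicity \cite{Pe}. This is a parabolic counterpart of the fixed-point argument in \cite{Lo}. However, the flow may become singular at the scale of the tiny copy, long before the kernel sees the cone.

We therefore use the flow only for a short time. At that time we record the relevant consequence of monotonicity as an operator inequality
\[
-4\Delta+R\ \ge\ \kappa\sum_j\frac{|\nabla p_j|^2}{p_j}+U(p),
\]
where $p$ is a discretized heat kernel. Approaching the desired final time corresponds to letting $\kappa\to\infty$. We increase $\kappa$ directly, adjusting the metric and $p$ to support the lowest eigenvalue. Adjustment can fail only at an almost critical configuration. There a Bochner formula bounds the rate of loss by $n/(2\kappa(1+\kappa))$, exactly the rate for the Euclidean heat kernel.

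The continuation works for families, so it can be applied to all the potentials dual to the logarithmic Sobolev inequality at once. Equivariant localization then yields a map of nonzero degree from the total space to a sphere. This map is arbitrarily contracting, and the weighted scalar curvature is uniformly positive where it is nonconstant. Gromov's band inequality gives the contradiction.

\section{Main results and notation}

All manifolds are smooth. For a conformal class $C$ on an oriented four-manifold and $e\in H^2(M;\mathbb Z)$, let $\|e\|_C$ be the $L^2$ norm of the harmonic representative. Thus $\|e\|_C^2\ge|e^2|$, with equality if the intersection form is definite. Theorem~\ref{thm:intro} follows from an inequality which does not require definiteness.

\begin{theorem}[Sharp classwise bound]\label{thm:main}
Let $M^4$ be closed, connected and oriented. For every conformal class $C$ and every $e\in H^2(M;\mathbb Z)$ with $e^2\ne0$,
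\[
Y(M,C)\le12\sqrt2\,\pi\,\|e\|_C^{1/3}.
\]
\end{theorem}

For indefinite forms the right side depends on $C$, and the theorem does not determine $\sigma(M)$.

A \emph{density} on $(N^n,g)$ is a function $\rho=v^2$ with $v\in H^1$ and $\int\rho=1$. We write
\begin{gather*}
\cF(\rho)=\int\bigl(4|\nabla v|^2+Rv^2\bigr),\qquad
\cH(\rho)=-\int\rho\log\rho,\\
\cW(\rho,t)=t\cF(\rho)+\cH(\rho)-\tfrac n2\log(4\pi t)-n .
\end{gather*}
If $F$ is a fixed component of a circle action, $e_{S^1}(\nu_F)$ denotes the equivariant Euler class of its normal bundle.

\begin{theorem}[Fixed points and entropy]\label{thm:entropy}
Let $S^1$ act isometrically on a closed connected oriented manifold $(N^n,g)$. Let $h:N\to[0,1]$ be smooth and invariant, and let $\theta\in(0,1)$ be a value which $h$ does not take on the fixed set. Suppose that
\begin{equation}\label{eq:residue}
\sum_{F\subset\{h>\theta\}}\int_F\frac1{e_{S^1}(\nu_F)}\ne0 .
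\end{equation}
For $\tau>0$, let $\mathcal B$ be the set of pairs $(\rho,t)$, with $\rho$ an invariant density, such that
\[
\text{either}\quad 0<t\le\tau\ \text{ and }\int h\rho=\theta,
\qquad\text{or}\quad t=\tau\ \text{ and }\int h\rho\ge\theta .
\]
Then $\inf_{\mathcal B}\cW\le0$.
\end{theorem}

The analytic content is contained in the next statement. For a function $f$, put
\[
d\m=e^{-f}dV,\qquad \dv_f=\dv-df,\qquad
\Ric_f=\Ric+\nabla^2f,\qquad R_f=R+2\Delta f-|\nabla f|^2 .
\]
Let $\mathsf S=\{p\in(0,\infty)^J:\sum p_j=1\}$. On a fibre bundle, metrics and derivatives are taken along the fibres, and all data are smooth on the total space.

\begin{theorem}[Stretching with sharp loss]\label{thm:stretch}
Let $X\to B$ be a bundle with closed connected $n$-dimensional fibres over a compact manifold, possibly with corners. Let $U:B\times\mathsf S\to\R$ be smooth, with $U+\sum p_j\log p_j$ convex in $p$. Suppose that a fibrewise metric $g$ and maps $p:X\to\mathsf S$, $\kappa_0:B\to(0,\infty)$ satisfy, as quadratic forms on each fibre,
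\begin{equation}\label{eq:hyp}
-4\Delta+R\ \ge\ \kappa_0\sum_j\frac{|\nabla p_j|^2}{p_j}+U(p).
\end{equation}
Then for every $\varepsilon>0$ there are $g'$, $f'$ and $p':X\to\mathsf S$ such that, pointwise and with respect to $g'$,
\[
|\nabla p'|\le\varepsilon,\qquad
R_{f'}\ge U(p')-\frac n2\log\Bigl(1+\frac1{\kappa_0}\Bigr)-\varepsilon .
\]
Moreover, $p'=p$ on every fibre where $\kappa_0\ge\kappa_*$ and $|\nabla p|_g\le1/\kappa_*$. Here $\kappa_*$ depends only on $\varepsilon$, $J$, a positive lower bound for the $p_j$, and bounds for $D_pU$ on compact subsets of $\mathsf S$.
\end{theorem}

We prove the three theorems in reverse order.

\section{Preliminaries}

\subsection{An energy of linear growth}

The errors in our Einstein equation will be small only in $L^1$. They can be tested against bounded tensors, so we use an energy with bounded flux. For $K\ge1$ and a vector $\xi$, set
\begin{gather*}
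W=\sqrt{1+|\xi|^2/K^2},\qquad V=\xi/W,\qquad L=2K^2(W-1),\\
L^*=2\xi\cdot V-L=2K^2(1-1/W),\qquad D=K\partial_KL=2K^2(W-1)^2/W .
\end{gather*}
Then $|V|<K$, $\nabla_\xi L=2V$, $L\le|\xi|^2$ and $L^*\le2|V|^2$. As a function of $V$, $L^*$ has gradient $2\xi$ and Hessian at least $2$. Hence
\begin{equation}\label{eq:fenchel}
L(\xi)\ge2V(\zeta)\cdot\xi-L^*(\zeta)+|V(\xi)-V(\zeta)|^2 .
\end{equation}
The identities $L=\xi\cdot V+D/2$ and $K^2|\xi-V|^2=D\,\xi\cdot V/2$ give
\begin{equation}\label{eq:defect}
K|\xi-V|\le\sqrt{DL},\qquad 0\le L-|V|^2\le\sqrt{DL}+D .
\end{equation}
The matrix $\partial V/\partial\xi$ is symmetric and at least $W^{-3}$. For $V=V(\nabla\phi)$ it follows that
\begin{equation}\label{eq:trace}
\tr(\nabla V\circ\nabla V)\ge W^{-6}|\nabla^2\phi|^2 .
\end{equation}

\begin{lemma}\label{lem:scalar}
Let $(N,g,f)$ be closed, $w\in C^\infty(N)$ and $a\in\{0,1\}$. Let $b$ be an increasing diffeomorphism from an open interval onto $\R$. Then
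\[
2\dv_fV(\nabla\phi)+aL^*(\nabla\phi)=b(\phi)+w
\]
has a unique smooth solution. It depends smoothly on the data, and $-\max w\le b(\phi)\le-\min w$.
\end{lemma}

\begin{proof}
The maximum principle gives the bound, uniqueness, and invertibility of the linearization. Differentiate the equation along $\nabla\phi$ at a maximum of $|\nabla\phi|$. The derivative of $L^*$ vanishes there, and commuting derivatives gives
\[
b'(\phi)|\nabla\phi|^2\le-2\Ric_f(V,\nabla\phi)-\nabla w\cdot\nabla\phi .
\]
Since $|V|<K$, the gradient is bounded. The equation is then uniformly elliptic, and the continuity method applies, starting at $w=0$.
\end{proof}

\subsection{Graphs and bands}

The following is a weighted form of the Schoen--Yau identity for Jang's equation \cite{SY81}.

\begin{lemma}\label{lem:graph}
Let $(N,g,f)$ be closed, $z\in C^\infty(N)$ and $\mu>0$. There are $g'\ge g$, $f'$ and $z'$, depending smoothly on the data, such that $\min z\le z'\le\max z$, $|\nabla z'|_{g'}\le1/\mu$, and
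\[
R_{f'}(g')\ge R_f(g)+\mu^2(z'-z)^2-2\mu|\nabla z|_g .
\]
\end{lemma}

\begin{proof}
Take $K=1$ and solve $H:=\dv_f(\nabla u/W)=u-\mu z$. Put $z'=u/\mu$, $g'=g+du^2$ and $f'=f+\log W$. Let $\nu$ and $\mathrm{II}$ be the normal and second fundamental form of the graph of $u$ in $N\times\R$. The Gauss equation, and the variation of $H$ under vertical translation, give
\begin{gather*}
R_f(g')=R_f(g)-2\Ric_f(\nu,\nu)+H^2-|\mathrm{II}|^2,\\
W\Delta'_f(W^{-1})+|\mathrm{II}|^2+\Ric_f(\nu,\nu)=-\langle\nabla H,\nabla u\rangle_g/W,
\end{gather*}
where $\Delta_f'$ is the drift Laplacian of $g'$. Therefore
\[
R_{f'}(g')=R_f(g)+H^2+|\mathrm{II}|^2+|\nabla\log W|_{g'}^2+2\langle\nabla H,\nabla u\rangle_g/W .
\]
The last term is at least $-2\mu|\nabla z|_g$.
\end{proof}

Our topological obstruction is the over-torical band inequality of Gromov \cite{Gr}. We need it in arbitrarily high dimensions, where it rests on the minimal slicing theory of Schoen and Yau \cite{SY22}. See \cite{BZ} for a recent approach to the singularities in such descent arguments.

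\begin{theorem}[Gromov]\label{thm:band}
Let $Z^d$ be a compact oriented Riemannian manifold with a map of nonzero degree $(Z,\partial Z)\to(T^{d-1}\times[0,1],T^{d-1}\times\{0,1\})$. If $R\ge\epsilon>0$, then the preimages of the two ends are at distance at most $4\pi/\sqrt\epsilon$.
\end{theorem}

The same conclusion holds if $R_f>\epsilon$. Indeed, the metric $g+e^{-2f/l}g_{T^l}$ on $Z\times T^l$ has scalar curvature $R_f-|\nabla f|^2/l$, and $l$ may be taken large.

\section{Almost critical configurations}\label{sec:critical}

\subsection{The eigenvalue}

Consider the data of Theorem~\ref{thm:stretch}. Choose $c>0$ with $p_j\ge2c$ for the initial map. We relax the condition that $P:=\sum p_j$ equal one. Extend the convex function $U+\sum p_j\log p_j$ to the positive orthant with homogeneity one, and use this to extend $U$. For $A>0$ put $U_A=U+A(P-1)^2$. Then
\begin{equation}\label{eq:hessU}
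D^2U_A(\zeta,\zeta)\ge-\sum_j\zeta_j^2/p_j+2A\Bigl(\sum_j\zeta_j\Bigr)^2 .
\end{equation}
Let $\beta(x)$ be a positive multiple of $(x-c)\log(x-c)+(2-x)\log(2-x)$, so small that $J|\beta|\le\varepsilon$. Choose a compact interval $I_A\subset(c,2)$ containing $[2c,1]$, outside whose interior
\[
|\beta'|>\sup\bigl\{|D_pU_A|:\ b\in B,\ p\in[c,2]^J\bigr\}.
\]
Fix a range $[\kappa_-,\kappa_+]\subset(0,\infty)$ for $\kappa$. For $\Lambda\ge1$, let
\[
K=K(\kappa)=\Lambda e^{\Lambda(\kappa_+-\kappa)}.
\]
For a metric $g$ on a fibre $N$ and a map $p:N\to I_A^J$, write $\xi_j=\nabla\log p_j$ and $V_j=V(\xi_j)$. Let $\lambda(g,p,\kappa)$ be the lowest eigenvalue of
\[
-4\Delta+R-\kappa\sum p_jL(\xi_j)-U_A(p)-\sum\beta(p_j),
\]
and let $e^{-f/2}$ be its normalized positive eigenfunction. This is a variant of the functional of \cite{Li}. Put
\[
\cK=\int\sum p_jL(\xi_j)\,d\m,\qquad
\mathcal D=\int\sum p_jD(\xi_j)\,d\m,\qquad
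\cT=\kappa\sum p_j\,\xi_j\otimes V_j\ge0 .
\]
First variations may be computed with $\m$ held fixed. Using Perelman's formula \cite[\S1.1]{Pe}, we find
\begin{equation}\label{eq:variation}
\partial_\kappa\lambda=-\cK+\kappa\Lambda\mathcal D,\qquad
d_g\lambda(\dot g)=-\int\langle\Ric_f-\cT,\dot g\rangle\,d\m .
\end{equation}

A \emph{background at scale $r$} is a metric $\hat g$ such that $r^{-2}\hat g$ has injectivity radius at least one and $|\nabla^i\mathrm{Rm}|\le1$ for $i\le10$. Every smooth metric is a background at all small scales. Let $\|\cdot\|$ be the $C^{2,1/2}$ norm of $r^{-2}\hat g$, where covariant two-tensors are first multiplied by $r^{-2}$. For $\Gamma>0$ let
\[
\mathcal P=\{q\in C^\infty(N,I_A^J):\ \|q\|\le\Gamma\}.
\]
Call $(g,p)$ \emph{admissible} if $p\in\mathcal P$ and $\|g-\hat g\|\le b_n$, where $b_n$ is a small dimensional constant. A \emph{direction} is a smooth pair $(\dot g,q)$ with $\|\dot g\|\le1$ and $q\in\mathcal P$.

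\begin{proposition}\label{prop:alternative}
Given $\varepsilon_1>0$, there are arbitrarily large $A$, and constants $\Lambda$, $\Gamma\ge4J$, $\gamma>0$, $r_0>0$, with the following property. For every background at scale $r\le r_0$, every admissible $(g,p)$ and every $\kappa\in[\kappa_-,\kappa_+]$, either
\begin{equation}\label{eq:good}
\partial_\kappa\lambda>-\frac n{2\kappa(1+\kappa)}-\varepsilon_1,
\end{equation}
or some direction satisfies $d\lambda(\dot g,q-p)>\gamma(1+\cK)$.
\end{proposition}

The essential feature is that $\gamma$ is independent of $r$ and of the background.

\subsection{Smoothing at the background scale}

If the second alternative fails, $\Ric_f-\cT$ is small only against tensors that are regular at scale $r$. A very short Ricci flow removes this restriction.

\begin{lemma}\label{lem:smooth}
Let $(g,p)$ be admissible, with $r$ small in terms of $A,\Lambda,\Gamma$. Suppose that $|d_g\lambda(\dot g)|\le\gamma'\|\dot g\|$ for all $\dot g$. Then $|\Ric_f|\le Cr^{-2}$. For every small $s>0$ there are a metric $g'$ and a probability measure $\m'=e^{-f'}dV_{g'}$, within factors $e^{\pm Cs}$ of $g$ and $\m$, such that
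\begin{align*}
\int\langle\Ric_{f'}(g'),H\rangle\,d\m'\ \ge\ &\int\langle\cT_0,H\rangle\,d\m'
-C\sqrt s\,\sup|\cT_0|\Bigl(1+r\int|\nabla H|\,d\m'\Bigr)\\
&-Cs\int\tr\cT\,d\m-C_s\gamma'
\end{align*}
for all smooth symmetric tensors $0\le H\le g'$ and $0\le\cT_0\le\cT$. Here $C=C(n)$ and $C_s=C(n,s)$.
\end{lemma}

\begin{proof}
Rescale so that $r=1$. The terms involving $p$ in the eigenvalue equation become $O(r)$ in $C^{1/2}$, because $L$ has linear growth. The potential and the eigenvalue are therefore bounded by dimensional constants. The Harnack and Schauder estimates bound $\nabla f$ in $C^{1,1/2}$. This proves the first assertion.

Solve the Ricci--DeTurck flow with background $\hat g$, together with a heat equation:
\[
\partial_tg=-2\Ric+\mathcal L_\Xi g,\qquad \partial_tf=\Delta f+\Xi f .
\]
Here $\Xi$ is the DeTurck field. For a dimensional time, $g_t-\hat g$ and $f_t-f$ are bounded in the parabolic $C^{2,1/2}$ norm. We take $g'=g_s$, and obtain $\m'$ by normalizing $\m_s=e^{-f_s}dV_{g_s}$. The normalization changes the inequality only by terms of the stated size.

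Along Ricci flow, the Ricci tensor and the Hessian of a solution of the heat equation both satisfy the Lichnerowicz heat equation. Thus $E_t=\Ric_{f_t}(g_t)$ solves the linear equation
\begin{equation}\label{eq:lich}
\partial_tE=\Delta_LE+\mathcal L_\Xi E .
\end{equation}
Let $H_t$ solve the adjoint equation with respect to $\m_t$, with $H_s=H$. It is a backward heat equation with a scalar drift and a zeroth-order term, both bounded in $C^{1/2}$. The maximum principle gives $|H_t|\le C$ and $H_0\ge-Csg$. Interior Schauder estimates give $\|H_0\|\le C_s$. Consequently
\[
\int\langle E_s,H\rangle\,d\m_s=\int\langle E_0,H_0\rangle\,d\m
\ge\int\langle\cT_0,H_0\rangle\,d\m-Cs\int\tr\cT\,d\m-C_s\gamma' .
\]
Finally, let $\cT_t$ solve \eqref{eq:lich} with initial value $\cT_0$. Then $\int\langle\cT_0,H_0\rangle d\m=\int\langle\cT_s,H\rangle d\m_s$, and $|\cT_t|+\sqrt t\,|\nabla\cT_t|\le C\sup|\cT_0|$. One integration by parts gives
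\[
\Bigl|\frac d{dt}\int\langle\cT_t,H\rangle\,d\m_t\Bigr|
\le Ct^{-1/2}\sup|\cT_0|\Bigl(1+\int|\nabla H|\,d\m'\Bigr).
\]
Integrate over $[0,s]$ and undo the rescaling.
\end{proof}

\subsection{The sharp energy bound}

\begin{proof}[Proof of Proposition~\ref{prop:alternative}]
The constants are chosen in the order $A$, $\Lambda$, $s$, $\Gamma$, and finally $\gamma,r_0$. We call a quantity \emph{negligible} if it can be made arbitrarily small with $A$ and $\Lambda$ fixed. We write $o(1)$ if this can be done with $A$ fixed. Constants $C$ are independent of all these choices, and $C_A$ depends only on $A$ among them. Suppose that both alternatives fail.

\medskip\noindent\emph{1. Almost minimality.}
Put $w_j=\partial_jU_A(p)$ and consider the convex functional
\[
\mathcal J(q)=\int\sum_j\bigl(\kappa q_jL(\nabla\log q_j)+\beta(q_j)+w_jq_j\bigr)\,d\m .
\]
Its derivative at $p$ is $-d_p\lambda$. Hence $\mathcal J(p)\le\mathcal J(q)+\gamma(1+\cK)$ for all $q\in\mathcal P$. A constant $q$ shows that $\cK\le C_A$. Since \eqref{eq:good} fails, \eqref{eq:variation} gives
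\begin{equation}\label{eq:contrary}
\mathcal D\le\frac{\cK}{\kappa\Lambda}=o(1),\qquad
\cK\ge\frac n{2\kappa(1+\kappa)}+\varepsilon_1 .
\end{equation}

Let $q$ be any smooth map into $I_A^J$ with $\mathcal J(q)\le\mathcal J(p)$, and apply the heat semigroup $S=e^{sr^2\Delta_f}$ to it. By Schauder estimates, $Sq\in\mathcal P$ if $\Gamma$ is large in terms of $s$. Since $\Ric_f\ge-Cr^{-2}$, we have
\[
|\nabla Sq_j|\le e^{Cs}S|\nabla q_j|,\qquad
\int|Sq_j-q_j|\,d\m\le Cr\int|\nabla q_j|\,d\m ;
\]
see \cite{Led} for the second inequality. Jensen's inequality shows that $\mathcal J(Sq)$ exceeds $\mathcal J(q)$ by at most a negligible amount. Thus $p$ minimizes $\mathcal J$ among all smooth maps into $I_A^J$, up to a negligible error.

Now replace $(g,\m)$ by the pair $(g',\m')$ of Lemma~\ref{lem:smooth}, and drop the primes. Almost minimality and \eqref{eq:contrary} persist up to negligible errors. Taking $\cT_0=0$ in that lemma shows that the negative part of $\Ric_f$ has negligible $L^1(\m)$ norm. All integrals in the rest of the proof are with respect to $\m$.

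\medskip\noindent\emph{2. An exact solution.}
By Lemma~\ref{lem:scalar} there are functions $\tilde p_j=e^{\phi_j}$ with values in $I_A$ such that
\begin{equation}\label{eq:exact}
\kappa\bigl(2\dv_f\tilde V_j+L^*(\nabla\phi_j)\bigr)=w_j+\beta'(\tilde p_j),
\qquad \tilde V_j=V(\nabla\phi_j).
\end{equation}
Multiply by $p_j-\tilde p_j$ and integrate. By \eqref{eq:fenchel} and the uniform convexity of $\beta$,
\[
\int\sum_j\bigl(|V_j-\tilde V_j|^2+|p_j-\tilde p_j|^2\bigr)\le C\bigl(\mathcal J(p)-\mathcal J(\tilde p)\bigr),
\]
which is negligible. Set
\[
\cG=\sum\tilde p_j\tilde V_j\otimes\tilde V_j,\qquad
Z=\sum\tilde p_j\tilde V_j,\qquad
a_j=\tr(\nabla\tilde V_j\circ\nabla\tilde V_j),\qquad I=\int\tr\cG .
\]
From \eqref{eq:defect} and \eqref{eq:contrary} we obtain
\begin{equation}\label{eq:close}
I=\cK+o(1),\qquad K\int|\nabla p_j-\tilde p_j\tilde V_j|=o(1).
\end{equation}

\medskip\noindent\emph{3. The Bochner formula.}
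Every vector field satisfies
\begin{equation}\label{eq:bochner}
\dv_f(\nabla_VV)-V\cdot\nabla\dv_fV=\tr(\nabla V\circ\nabla V)+\Ric_f(V,V).
\end{equation}
Apply this to $\tilde V_j$ and integrate against $2\kappa\tilde p_j$. Using $2\nabla\phi_j\cdot\nabla_{\tilde V_j}\tilde V_j=\tilde V_j\cdot\nabla L^*$ and \eqref{eq:exact}, we get
\[
2\kappa\int\Bigl(\sum\tilde p_ja_j+\langle\Ric_f,\cG\rangle\Bigr)
=-\int\sum\tilde p_j\tilde V_j\cdot\nabla\bigl(w_j+\beta'(\tilde p_j)\bigr).
\]
The contribution of $\beta$ is nonpositive. By \eqref{eq:hessU} and \eqref{eq:close},
\begin{equation}\label{eq:B1}
2\kappa\int\Bigl(\sum\tilde p_ja_j+\langle\Ric_f,\cG\rangle\Bigr)+2A\int|Z|^2\le I+o(1).
\end{equation}
In particular $\int a_j\le C_A$.

Let $\chi_Q$ be a smooth cutoff depending on $\sum|\nabla\phi_j|^2$, equal to one below $Q^2$ and to zero above $4Q^2$. By \eqref{eq:trace}, $\int|\nabla(\chi_Q\cG)|$ is bounded in terms of $A,\Lambda,Q$. Apply Lemma~\ref{lem:smooth} to a multiple of $\chi_Q\cG$, with $\cT_0=\kappa\sum p_jV_j\otimes V_j$. For fixed $Q$ it gives
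\[
\int\langle\Ric_f,\cG\rangle\ge\kappa\int\chi_Q|\cG|^2
\]
up to a negligible error. The set where $\chi_Q\ne1$ has measure at most $C_A/Q$, because $\mathcal J(\tilde p)\le C_A$. Also $|\cG|\le CK^2$. Taking $Q$ large in terms of $A$ and $\Lambda$, we conclude that
\begin{equation}\label{eq:B2}
2\kappa\int\sum\tilde p_ja_j+2\kappa^2\int|\cG|^2+2A\int|Z|^2\le I+o(1).
\end{equation}

\medskip\noindent\emph{4. Bounds independent of $A$.}
Since $\int|\cG|^2\ge I^2/n$ and $\tilde p_j\ge c$, inequality \eqref{eq:B2} gives
\[
I+\int a_j+\int|\tilde V_j|^4+A\int|Z|^2\le C .
\]
The function $a_j+\Ric_f(\tilde V_j,\tilde V_j)$ has negligible negative part. Its integral is therefore at most $C$, by \eqref{eq:B1}. By \eqref{eq:bochner} this integral equals $\int(\dv_f\tilde V_j)^2$. Equation \eqref{eq:exact} now bounds $2A(P-1)+\beta'(p_j)$ in $L^2$ for each $j$. Where $P\le1$ we have $\beta'(p_j)\le C$. Where $P\ge1$, some $p_j\ge1/J\ge2c$, and $\beta'(p_j)\ge-C$ for that index. It follows that
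\[
\int(\tilde P-1)^2\le CA^{-2}+o(1),\qquad\tilde P=\sum\tilde p_j .
\]

\medskip\noindent\emph{5. The Hessian term.}
Let $A\to\infty$, choosing the other constants so that $\Lambda\to\infty$ and every $o(1)$ tends to zero. Now keep $Q$ fixed. On the support of $\chi_Q$, the factors $W$ tend uniformly to one. Hence on this support $\nabla^2\phi_j$ and $\Delta_f\phi_j$ are bounded in $L^2$, and $\nabla\tilde P\to0$ in $L^2$. Put $\cG_0=\sum\tilde p_j\,d\phi_j\otimes d\phi_j$. Since $\sum\tilde p_j\nabla^2\phi_j=\nabla^2\tilde P-\cG_0$, expansion of $\sum\tilde p_j|\nabla^2\phi_j+\cG_0|^2\ge0$ gives
\[
\sum\tilde p_j|\nabla^2\phi_j|^2\ge(2-\tilde P)|\cG_0|^2-2\langle\nabla^2\tilde P,\cG_0\rangle .
\]
Multiply by $\chi_Q$ and integrate. The last term tends to zero after integration by parts, because $\dv_f(\chi_Q\cG_0)$ is bounded in $L^2$. The $L^4$ bound gives $\int(1-\chi_Q)\tr\cG\le C/Q^2$. Therefore
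\[
\liminf\Bigl(\int\sum\tilde p_ja_j-\frac{I^2}n\Bigr)\ge-\frac C{Q^2}.
\]
Let $Q\to\infty$ and insert this in \eqref{eq:B2}. We obtain
\[
\limsup\Bigl(\frac{2\kappa(1+\kappa)}nI^2-I\Bigr)\le0 .
\]
This contradicts \eqref{eq:contrary} and \eqref{eq:close}.
\end{proof}

\section{Continuation in the coupling constant}

We now increase $\kappa$ simultaneously on all fibres. The background scale may deteriorate from one step to the next. This is harmless, because the step length does not depend on it.

\begin{proof}[Proof of Theorem~\ref{thm:stretch}]
It suffices to obtain the conclusion with a fixed multiple of $\varepsilon$.

\medskip\noindent\emph{1. Choice of constants.}
Let $\ell$ be a Lipschitz constant for both $p\mapsto p/P$ and $\hat U(p):=U(p/P)$ on $[c,2]^J$. Choose $\mu$, and then $\kappa_*\ge2\mu$, so that
\[
\ell^2/\mu^2\le\varepsilon,\qquad \ell\sqrt J/\mu\le\varepsilon,\qquad 8J\mu^2/\kappa_*\le\varepsilon .
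\]
Choose a smooth function $\kappa_1\ge\max\{\kappa_0,\kappa_*/2\}$ on $B$, equal to $\kappa_0$ where $\kappa_0\ge\kappa_*$. Put $\kappa_-=\min\kappa_0$ and $\kappa_+=\max\kappa_1$. Apply Proposition~\ref{prop:alternative} with $\varepsilon_1=\varepsilon/\kappa_+$, taking $A$ so large that $U_A\ge\hat U-\varepsilon$ on $[c,2]^J$. By \eqref{eq:hyp}, initially $\lambda(g,p,\kappa_0)\ge-\varepsilon$.

\medskip\noindent\emph{2. The deformation.}
Let $\kappa=\kappa_0+t(\kappa_1-\kappa_0)$ for $0\le t\le1$. Suppose that a smooth family $(g,p)$ has been constructed at some value of $t$. Take its metrics as backgrounds, at a common scale $r\le r_0$ so small that $p\in\mathcal P$.

At each admissible configuration there is a direction for which
\[
\partial_\kappa\lambda+\gamma^{-1}d\lambda(\dot g,q-p)>-\frac n{2\kappa(1+\kappa)}-\varepsilon_1 .
\]
In the first alternative we take $(0,p)$; in the second we use $\partial_\kappa\lambda\ge-\cK$. The inequality is open and affine in the direction, and the directions form a convex set with interior. Hence, for any smooth admissible family, a partition of unity on $B$ produces a smooth family of such directions.

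Advance by Euler steps with velocity $(\kappa_1-\kappa_0)\gamma^{-1}(\dot g,q-p)$, choosing new directions after each step. The family remains admissible over a $t$-interval of length $b_n\gamma/\kappa_+$. Admissible configurations are precompact in $C^2$, so $d\lambda$ is uniformly continuous on them. The total discretization error therefore tends to zero with the step size.

At the end of this interval, choose new backgrounds and repeat. After finitely many repetitions we reach $t=1$. Since
\[
\int_{\kappa_0}^\infty\frac{n\,d\kappa}{2\kappa(1+\kappa)}=\frac n2\log\Bigl(1+\frac1{\kappa_0}\Bigr)=:d_0,
\]
we can arrange that $\lambda\ge-d_0-3\varepsilon$. Fibres with $\kappa_1=\kappa_0$ are unchanged. The eigenvalue equation gives the pointwise inequality
\[
R_f\ge\kappa_1\sum p_jL(\xi_j)+\hat U(p)-d_0-5\varepsilon .
\]

\medskip\noindent\emph{3. Lipschitz control.}
By \eqref{eq:fenchel}, $L(\xi)\ge2a|\xi|-2a^2$ for $0\le a\le1$. Taking $a=\mu/\kappa_1$ gives
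\[
\kappa_1\sum p_jL(\xi_j)\ge2\mu\sum|\nabla p_j|-\varepsilon .
\]
Apply Lemma~\ref{lem:graph} successively to $p_1,\dots,p_J$. The metric only increases. We obtain $g'$, $f'$ and $q:X\to[c,2]^J$ with $|\nabla q_j|_{g'}\le1/\mu$ and
\[
R_{f'}\ge\hat U(p)+\mu^2|q-p|^2-d_0-6\varepsilon .
\]
Choose $\chi:B\to[0,1]$ equal to one on the fibres specified in the theorem, and supported on fibres where $|\nabla p|<1/\mu$. Let $p'$ be the normalization of $q'=\chi p+(1-\chi)q$. Then $|\nabla p'|_{g'}\le\varepsilon$, and
\[
\hat U(p)+\mu^2|q-p|^2\ge\hat U(q')-\ell|q-p|+\mu^2|q-p|^2\ge U(p')-\varepsilon .\qedhere
\]
\end{proof}

\section{Fixed points and invariant densities}

We use three standard facts about a Ricci flow $g(t)$, $0\le t\le t_0$, on a closed manifold. Let $\rho_y$ be the density at time zero of the conjugate heat kernel based at $(y,t_0)$. Then
\begin{equation}\label{eq:kernel}
\cH(\rho_y)\le\frac n2\log(4\pi t_0)+\frac n2,\qquad
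\int\frac{|\nabla_y\rho_y|_{g(t_0)}^2}{\rho_y}\,dV_{g(0)}\le\frac n{2t_0};
\end{equation}
see \cite{HN} and \cite[Proposition~4.2]{Ba}. Also, $\cF'\ge2\cF^2/n$ along conjugate heat flows \cite{Pe}. For $T>t_0$ this implies
\begin{equation}\label{eq:F}
\frac d{dt}\bigl((T-t)^2\cF\bigr)\ge-\frac n2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
Suppose that $\cW>5\epsilon>0$ on $\mathcal B$. Note that \eqref{eq:residue} forces $n$ to be even.

The level set $\{h=\theta\}$ contains no fixed point. Fourier expansion along orbits gives finitely many smooth complex functions $\psi_j$, of nonzero weights $l_j$ under $S^1$, with no common zero on that set. Run the Ricci flow from $g$ for a time $t_0<\tau$. If $t_0$ is small, then
\begin{equation}\label{eq:anchor}
y\longmapsto\Bigl(\int h\rho_y-\theta,\ \Bigl(\int\psi_j\rho_y\Bigr)_j\Bigr)\quad\text{is nowhere zero},
\end{equation}
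and $\int h\rho_y-\theta$ has the sign of $h(y)-\theta$ at fixed points. Choose a heat operator $S=e^{\eta\Delta_g}$, $\eta>0$, such that $\cH(S\rho_y)<\cH(\rho_y)+\epsilon$ for all $y$. The function $\cH(S\rho)$ is weakly continuous on probability measures, and is at least $\cH(\rho)$ on densities.

\medskip\noindent\emph{1. A finite-dimensional family of potentials.}
Extend $\cF$ by $+\infty$ to all probability measures. It is convex and weakly lower semicontinuous, so
\[
\cF(\rho)=\sup\Bigl\{\int\cV\,d\rho:\ \cV\in C^\infty(N),\ -4\Delta+R\ge\cV\Bigr\}.
\]
For invariant $\rho$, averaging allows us to take $\cV$ invariant. Let $\mathcal B_0$ be the compact set of pairs $(\rho,T)$ defined as $\mathcal B$ is, but with probability measures and $T\ge t_0$. Near each point of $\mathcal B_0$, one invariant potential satisfies
\begin{equation}\label{eq:dual}
T\int\cV\,d\rho+\cH(S\rho)-\frac n2\log(4\pi T)-n>4\epsilon .
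\end{equation}
Finitely many neighborhoods suffice. We may take them to be defined by $T$ and finitely many moments
\[
z_0(\rho)=\Bigl(\int h_i\,d\rho\Bigr)_{i=1}^d,\qquad h_1=h,\quad|h_i|\le1,
\]
where the $h_i$ are smooth and invariant. A partition of unity gives a smooth family of invariant potentials $\cV_\alpha\le-4\Delta+R$, indexed by $\alpha=(a,T)\in\R^d\times[t_0,\tau]$. It has the property that \eqref{eq:dual} holds on $\mathcal B_0$ with $\alpha=(z_0(\rho),T)$.

For $T_0\in[t_0,\tau)$, let $\mathcal A$ be the following $d$-cell of parameters. The coordinates $a_2,\dots,a_d$ range over $[-2,2]$, and $(a_1,T)$ follows the polygonal arc
\[
(\theta,T_0)\longrightarrow(\theta,\tau)\longrightarrow(2,\tau).
\]
We parametrize the arc smoothly, with zero speed at its corner. Put
\[
\Theta(\rho,\alpha)=\Bigl(z_0(\rho)-a,\ \Bigl(\int\psi_j\,d\rho\Bigr)_{j=1}^m\Bigr)\in\R^d\oplus\mathbb C^m .
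\]
A measure annihilating all functions of nonzero weight is invariant. By compactness we can therefore enlarge the list of $\psi_j$, and choose $\delta\in(0,1)$ independent of $T_0$, so that
\begin{equation}\label{eq:positive}
\alpha\in\mathcal A,\quad|\Theta(\rho,\alpha)|<\delta
\quad\Longrightarrow\quad\text{\eqref{eq:dual} holds with }\cV=\cV_\alpha .
\end{equation}
We may assume that $k:=m-n/2\ge0$ and that the vector in \eqref{eq:anchor} has length at least $3\delta$.

\medskip\noindent\emph{2. A nonzero degree.}
Let
\[
X=\mathcal A\times\bigl(N\times_{S^1}S^{2k+1}\bigr)\longrightarrow B=\mathcal A\times\CP^k .
\]
Let $\mathcal E\to\CP^k$ be the bundle associated with $\R^d\oplus\mathbb C^m$. Its rank $D=d+2m$ equals $\dim X$. The equivariant map $\Theta^0(\alpha,y)=\Theta(\rho_y,\alpha)$ defines a section of the pullback of $\mathcal E$. It has length at least $3\delta$ on the face $T=T_0$, and at least one on the other faces of $\partial X$.

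We compute its relative Euler number by localization \cite{AB}. For a fixed point $y$, the map $\alpha\mapsto z_0(\rho_y)-a$ has degree zero about the origin if $h(y)<\theta$. Otherwise it has degree $\pm1$, with sign independent of $y$. Write $u$ for the generator of $H^2(BS^1)$. The equivariant integral over $\mathcal A\times N$ of the pulled-back Thom class is thus
\[
\pm\,l_1\cdots l_m\,u^m\sum_{F\subset\{h>\theta\}}\int_F\frac1{e_{S^1}(\nu_F)} .
\]
This is a nonzero multiple of $u^k$. Its value on $\CP^k$ is the relative Euler number, which is therefore nonzero.

The Thom space of $\mathcal E$ has dimension $D+2k\le2D-2$. In this range, cohomotopy and cohomology agree rationally \cite{Se}. Hence there is a smooth map $\Pi:\mathcal E\to S^D$, equal to a base point $*$ outside the $\delta$-disc bundle, which pulls back the generator to a nonzero multiple of the Thom class. Then $\Pi\circ\Theta^0:(X,\partial X)\to(S^D,*)$ has nonzero degree.

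\medskip\noindent\emph{3. The initial inequality.}
Take a fine partition of unity on $N\times_{S^1}S^{2k+1}$, and perturb it slightly to a strictly positive one $\chi_1,\dots,\chi_J$. On each fibre define
\[
p_j(y)=\int\chi_j\rho_y\,dV_g,\qquad
\rho[p]=\sum_jp_j\,\frac{\chi_j}{\int\chi_j\,dV_g}\quad(p\in\mathsf S).
\]
We can make $\rho[p(y)]$ weakly as close to $\rho_y$ as we please, uniformly on $X$ and in $T_0$.

Now take $T_0>t_0$. On a fibre with parameter $\alpha=(a,T)$, use
\[
g_\alpha=\frac T{(T-t_0)^2}\,g(t_0),\qquad\kappa_0=\frac{t_0}{T-t_0}.
\]
Integrating \eqref{eq:F} and using $\cV_\alpha\le-4\Delta_g+R_g$ gives
\[
-4\Delta_{g_\alpha}+R_{g_\alpha}\ \ge\ T\int\cV_\alpha\rho_y-\frac{nt_0}{2T}.
\]
By Cauchy--Schwarz and \eqref{eq:kernel},
\[
\kappa_0\sum\frac{|\nabla p_j|^2_{g_\alpha}}{p_j}\le\frac{n(T-t_0)}{2T}.
\]
The entropy bound in \eqref{eq:kernel} now shows that, for a sufficiently fine partition, \eqref{eq:hyp} holds with
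\[
U(p)=T\int\cV_\alpha\rho[p]+\cH(S\rho[p])-\frac n2\log(4\pi t_0)-n-2\epsilon .
\]
Cauchy--Schwarz also gives $D^2U(\zeta,\zeta)\ge-\sum\zeta_j^2/p_j$, which is the required convexity.

\medskip\noindent\emph{4. The contradiction.}
Let $0<\varepsilon<\epsilon$. The constant $\kappa_*$ of Theorem~\ref{thm:stretch} is independent of $T_0$. As $T_0\downarrow t_0$, we have $\kappa_0\to\infty$ and $|\nabla p|_{g_\alpha}\to0$ on the face $T=T_0$. We can thus choose $T_0$ and obtain $(g',f',p')$ with $p'=p$ on that face. Since $1+1/\kappa_0=T/t_0$,
\[
R_{f'}\ge T\int\cV_\alpha\rho[p']+\cH(S\rho[p'])-\frac n2\log(4\pi T)-n-3\epsilon .
\]
Let $\Psi=\Pi\circ\Theta(\rho[p'],\alpha)$. On $\partial X$, the segment from $\Theta^0$ to $\Theta(\rho[p'],\alpha)$ avoids the $\delta$-disc bundle. Hence $\Psi$ has nonzero degree. By \eqref{eq:positive}, $R_{f'}>\epsilon$ wherever $\Psi\ne*$. Along the fibres, $|d\Psi|\le C\varepsilon$, with $C$ independent of $\varepsilon$.

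Choose a connection on $X\to B$, and add to $g'$ a very large multiple of a metric on $B$. The weighted scalar curvature of the total space converges uniformly to the fibrewise one, and the horizontal derivatives of $\Psi$ tend to zero. Thus we may assume that $|d\Psi|\le2C\varepsilon$ on $X$, and that $R_{f'}>\epsilon/2$ wherever $\Psi\ne*$.

Fix a band $T^{D-1}\times[0,1]\subset S^D\setminus\{*\}$, and perturb its ends to be transverse to $\Psi$. Its preimage lies in the interior of $X$ and maps to it with nonzero degree. The width of the preimage is at least a fixed multiple of $1/\varepsilon$. For small $\varepsilon$, this contradicts Theorem~\ref{thm:band}.
\end{proof}

\section{The cone over the circle bundle}

We return to dimension four and write $Y=Y(M,C)$. The first lemma handles the radial direction of the cone. It refines the transport proof of the logarithmic Sobolev inequality in \cite{CE}.

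\begin{lemma}\label{lem:radial}
If $\rho$ is a radial density on $\R^6$ and $y=8\int\rho/r^2$, then
\[
\cW(\rho,1)\ge2(y-1-\log y).
\]
\end{lemma}

\begin{proof}
By approximation, assume that $\rho$ is smooth, positive, and Gaussian outside a compact set. Write $\mathbb E$ for integration against $\rho$. Put $x=y/8$ and $\omega=(\log\rho)'+4/r$. Integration by parts gives
\[
\mathbb E(\omega/r)=0,\qquad\mathbb E\,\omega^2=\cF(\rho)-16x .
\]
Let $T(r)$ be the increasing radial map transporting $\rho$ to $(4\pi)^{-3}e^{-r^2/4}$, and let $l=\mathbb E(T/r)$. Then $\mathbb E\,T^2=12$, and
\[
\mathbb E(T'+T/r)=-\mathbb E\Bigl[\Bigl(T-\frac l{xr}\Bigr)\omega\Bigr]
\le\cF(\rho)-16x+3-\frac{l^2}{4x}.
\]
The Jacobian is $T'(T/r)^5$. Apply $\log t\le t-1$ to $T'$ and one factor $T/r$, and Jensen's inequality to the other four factors. This gives
\[
-\cH(\rho)\le-3\log(4\pi)-2+\cF(\rho)-16x-\frac{l^2}{4x}+4\log l .
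\]
The last two terms sum to at most $2\log(8x)-2$.
\end{proof}

Next we choose a representative of $C$ adapted to the bundle curvature. Its conformal factor solves a Lichnerowicz equation; compare \cite{HPP}.

\begin{lemma}\label{lem:gauge}
Suppose that $Y>0$ and that a two-form $\Omega$ satisfies $72\int|\Omega|^2<Y^2$. Then some $g\in C$ has $R_g\ge12+\frac32|\Omega|_g^2$.
\end{lemma}

\begin{proof}
Start with $g_0\in C$ of positive scalar curvature. Choose a smooth $q>|\Omega|^2/2$ with $\int q<Y^2/144$. Put $\varphi_0=0$ and solve successively
\[
(-6\Delta+R)\varphi_{i+1}=12\varphi_i^3+3q/\varphi_{i+1},\qquad\varphi_{i+1}>0 .
\]
Small and large constants are sub- and supersolutions, and the maximum principle shows that the sequence increases. For $x_i=\|\varphi_i\|_4^2$, the definition of $Y$ gives
\[
Yx_{i+1}\le12x_ix_{i+1}+3\int q .
\]
If $x_i\le Y/24$, then $x_{i+1}\le6Y^{-1}\int q<Y/24$. Thus the sequence is bounded in $L^4$ and $H^1$. Its limit solves $(-6\Delta+R)\varphi=12\varphi^3+3q/\varphi$, is bounded below by $\varphi_1$, and is smooth by the usual critical regularity argument \cite{Tr}. Take $g=\varphi^2g_0$.
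\end{proof}

\begin{proposition}\label{prop:cone}
Suppose that $e^2\ne0$ and $Y>12\sqrt2\,\pi\|e\|_C^{1/3}$. The circle bundle $\Sigma\to M$ with Euler class $e$ has an invariant metric $g_\Sigma$ with $R_\Sigma\ge12$ and the following property. On the cone $dr^2+r^2g_\Sigma$, the entropy $\cW(\rho,t)$ has a positive lower bound over all $t>0$ and all compactly supported invariant densities.
\end{proposition}

\begin{proof}
By hypothesis we can choose $w$ with
\[
\frac{288\pi^2}{Y^2}<w<\frac Y{12\sqrt2\,\pi\|e\|_C}.
\]
Let $\vartheta$ be a connection form of period $2\pi$ with harmonic curvature, and put $\Omega=w\,d\vartheta$. Then $\int|\Omega|^2=4\pi^2w^2\|e\|_C^2$, so Lemma~\ref{lem:gauge} applies. Set $g_\Sigma=g+w^2\vartheta^2$. Its scalar curvature is $R_\Sigma=R_g-|\Omega|^2/2$, which is at least $12$ and at least $\frac23R_g+4$. Hence every function $v$ on $M$ satisfies
\begin{equation}\label{eq:base}
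\int_M\bigl(4|\nabla v|^2+(R_\Sigma-20)v^2\bigr)\,dV_g\ge\tfrac23Y\|v\|_4^2-16\|v\|_2^2 .
\end{equation}

The cone has scalar curvature $(R_\Sigma-20)/r^2$. By scaling, assume $t=1$. For $\rho=v(r,x)^2$ with $x\in M$, put
\[
a(x)=\int v^2r^5\,dr,\qquad b(x)=8\int v^2r^3\,dr,\qquad d\mu=2\pi w\,dV_g .
\]
Thus $\int a\,d\mu=1$. Since the unit five-sphere has volume $\pi^3$, Lemma~\ref{lem:radial} gives, wherever $a>0$,
\[
\int\bigl(4v_r^2-v^2\log v^2\bigr)r^5\,dr-\bigl(3\log(4\pi)+6\bigr)a
\ge2b-2a-a\log\frac{\pi^3b^2}a .
\]
Let $z=\|b\|_{L^2(M,g)}$. By \eqref{eq:base} and Minkowski's inequality, the remaining terms of $\cW$ contribute at least
\[
\frac{\pi wY}6z-2\int b\,d\mu .
\]
On adding, the terms linear in $b$ cancel. Jensen's inequality and minimization in $z$ yield
\[
\cW(\rho,1)\ge\frac{\pi wY}6z-2-\log(2\pi^4wz^2)\ge\log\frac{wY^2}{288\pi^2}>0 .\qedhere
\]
\end{proof}

The inequality survives at large scales when the vertex is replaced by a copy of $M$.

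\begin{lemma}\label{lem:cap}
The complex line bundle over $M$ with Euler class $e$ has an invariant metric $G$ which equals this cone outside a compact set. For some $C_0>0$ and $c_0\in(0,1)$, all compactly supported invariant densities satisfy
\[
\cW(\rho,t)\ge-C_0\quad\text{for all }t,\qquad
\cW(\rho,t)\ge c_0\quad\text{for all sufficiently large }t,
\]
where the threshold for $t$ is independent of $\rho$.
\end{lemma}

\begin{proof}
Let $\varphi(s)$ be concave and nondecreasing, equal to $w\sin(s/w)$ near zero and to $w$ for large $s$. The smooth metric $G_0=ds^2+g+\varphi^2\vartheta^2$ has
\[
R_{G_0}=R_g-\tfrac12\varphi^2|d\vartheta|^2-2\varphi''/\varphi\ge12 .
\]
Put $G=e^{2\psi(s)}G_0$, where $\psi$ is constant off the cylindrical part, $0\le\psi'\le1$, $\psi''\le1$, and $\psi'=1$ for large $s$. For $v=e^{-2\psi}u$, the conformal transformation law gives
\[
\int\bigl(3|\nabla v|^2+R_Gv^2\bigr)dV_G
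=\int\bigl(3|\nabla u|^2+(R_{G_0}-4\psi''-8\psi'^2)u^2\bigr)dV_{G_0}\ge0 .
\]
The Sobolev inequality on a manifold with a conical end now gives $\cF(v^2)\ge\int|\nabla v|^2\ge c\|v\|_3^2$. By Jensen, $\cH(v^2)\ge-3\log\|v\|_3^2$. This proves the first assertion.

For the second, let $t_i\to\infty$ and consider invariant densities $v_i^2$ for $G/t_i$ with $\cW(v_i^2,1)\le1$. The preceding inequalities bound $\|v_i\|_3$. The nonconical region shrinks to the vertex. We can therefore choose radial logarithmic cutoffs with $\chi_i^2+\zeta_i^2=1$, with $\zeta_i$ supported in the cone, and with
\[
\operatorname{Vol}(\operatorname{supp}\chi_i)+\|\nabla\chi_i\|_6+\|\nabla\zeta_i\|_6\longrightarrow0 .
\]
By H\"older's inequality, both $m_i=\int\chi_i^2v_i^2$ and the localization error in $\cF$ tend to zero. Let $c_1>0$ be the bound in Proposition~\ref{prop:cone}. Concavity of $\cH$ gives
\[
\cW(v_i^2,1)\ge-C_0m_i+c_1(1-m_i)-o(1).
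\]
Any $c_0<\min\{c_1,1\}$ will do.
\end{proof}

\section{Proof of the sharp Yamabe bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the inequality fails, and take $G$, $C_0$, $c_0$ from Lemma~\ref{lem:cap}. Let $N^6$ be the $S^2$-bundle obtained by compactifying the fibres of the line bundle. Give it an invariant metric equal to $\delta^2G$ on $\{r\le5\}$, where $r$ is the cone radius of $\delta^2G$. We arrange that the metric on $\{r\ge1\}$ is independent of the small parameter $\delta$.

Choose an invariant function $h:N\to[0,1]$ equal to one on $\{r\le2\}$ and zero on $\{r\ge3\}$. Define $\theta$ by $\log(1/(2\theta))=C_0+1$. The only fixed component in $\{h>\theta\}$ is the zero section, and its residue is
\[
\int_M\frac1{u+e}=\frac{e^2}{u^3}\ne0 .
\]
We show that the conclusion of Theorem~\ref{thm:entropy} fails for suitable $\tau$ and $\delta$.

Choose invariant cutoffs with $\chi_1^2+\chi_2^2+\chi_3^2=1$, supported respectively in $\{r<2\}$, $\{1<r<4\}$ and $\{r>3\}$. Let $\mu_i(t)$ be the infimum of $\cW(\cdot,t)$ over invariant densities supported in the corresponding region. For an invariant density $\rho$, put $m_i=\int\chi_i^2\rho$. Localize $\cF$, and use concavity of $\cH$ together with the disjointness of the first and third regions. This gives
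\begin{equation}\label{eq:local}
\cW(\rho,t)\ge\sum_im_i\mu_i(t)+m_1\log\frac{m_1+m_3}{m_1}-Ct,
\qquad m_1\le\int h\rho\le m_1+m_2,
\end{equation}
with $C$ independent of $\delta$.

As $t\to0$, we have $\mu_3(t)\ge-o(1)$ by \cite[\S3.1]{Pe}. The action is free on the second region. The logarithmic Sobolev inequality on its five-dimensional quotient therefore gives $\mu_2(t)\ge-\frac12\log t-C$. Choose $\tau$ so that, for $t\le\tau$,
\[
\mu_2(t)\ge2C_0+2,\qquad\min\{\mu_3(t),0\}-Ct\ge-\theta c_0/2 .
\]
By Lemma~\ref{lem:cap}, $\mu_1(t)\ge-C_0$ for all $t$, and we can now choose $\delta$ so that $\mu_1(\tau)\ge c_0$.

If $t=\tau$ and $\int h\rho\ge\theta$, then \eqref{eq:local} gives
\[
\cW(\rho,t)\ge c_0(m_1+m_2)-\theta c_0/2\ge\theta c_0/2 .
\]
Suppose instead that $t\le\tau$ and $\int h\rho=\theta$. If $m_2\ge1/2$, then $\cW(\rho,t)\ge1-\theta c_0/2$. Otherwise the logarithm in \eqref{eq:local} is at least $C_0+1$, and
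\[
\cW(\rho,t)\ge m_1+m_2-\theta c_0/2\ge\theta c_0/2 .
\]
Thus $\inf_{\mathcal B}\cW>0$, contradicting Theorem~\ref{thm:entropy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
By Donaldson's theorem \cite{Do}, a definite intersection form of a closed oriented smooth four-manifold is diagonalizable over $\mathbb Z$, whatever the fundamental group. Hence there is an integral class with $|e^2|=1$. It satisfies $\|e\|_C=1$ for every $C$, and Theorem~\ref{thm:main} gives $\sigma(M)\le12\sqrt2\,\pi$.

For the reverse inequality, recall that $\sigma(\CP^2)=12\sqrt2\,\pi$ and $\sigma(S^1\times S^3)=\sigma(S^4)$; see \cite{Le,Ko,Sc}. For manifolds with positive Yamabe invariant, Kobayashi \cite{Ko} proved that
\[
\sigma(M_1\#M_2)\ge\min\{\sigma(M_1),\sigma(M_2)\}.
\]
Therefore $\sigma\bigl(k\CP^2\,\#\,l(S^1\times S^3)\bigr)=12\sqrt2\,\pi$.
\end{proof}

\end{document}
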